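\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{Assump}[theorem]{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cc}{\mathsf c}
\newcommand{\nn}{\mathsf n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title{Time-periodic vibrations of the elastic string and standing Alfv\'en waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geometrically exact equations of a vibrating string form a quasilinear hyperbolic system with two wave speeds, whose longitudinal waves typically steepen into shocks. We prove that the transverse normal modes nevertheless persist as exact, shock-free, time-periodic planar vibrations, provided that the ratio of the speeds is irrational and one explicit inequality holds. Under Hooke's law this covers all tensions except countably many. We also construct standing Alfv\'en waves in compressible ideal magnetohydrodynamics.

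Both results follow from a theorem on systems $u_{tt}=\partial_x\nabla W(u_x)$ with a linearly degenerate family. As in the work of Chatzikaleas--Smulevici on the Yang--Mills equations, the quadratic terms are non-resonant and enter the resonant system through their backreaction. Here the backreaction cancels the cubic self-interaction and makes the 1--mode a non-degenerate zero. The Diophantine condition of Bambusi--Paleari is imposed on the rotation numbers of all the characteristic families, instead of the frequency. The admissible amplitudes form a Cantor--like set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Shock formation for the vibrating string}
A string with fixed ends cannot radiate, so that non-linear effects accumulate as waves cross it again and again. For the scalar model $u_{tt}=K(u_x)^2u_{xx}$, the outcome is known. Under mild non-degeneracy assumptions on $K$, small non-trivial smooth solutions break down, by results of Lax \cite{Lax} and Klainerman--Majda \cite{KM}. In particular, they cannot be periodic in time. An actual string moves both across and along itself, and its equations form a system with two speeds \cite{Ant}. The transverse family is linearly degenerate, whereas the longitudinal family is genuinely non-linear for a typical material.

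\subsection{The problem of pure tones}
Perturbative treatments of the non-linear string go back to Kirchhoff \cite{Kir} and Carrier \cite{Car}, see also \cite{KT,Nar,Ant}. They predict that a transverse mode continues to a periodic motion whose pitch depends on the amplitude. Kirchhoff's model does have such solutions, but it discards the longitudinal inertia, and with it the mechanism that creates shocks. To our knowledge, it has remained open whether the exact equations of a general string admit planar periodic vibrations of this kind.

The same question arises in magnetohydrodynamics. Travelling Alfv\'en waves are exact solutions, but a standing one drives magnetosonic waves through its magnetic pressure (compare \cite{Hol}), and these can form shocks. We answer both questions positively.

\subsection{The string and the magnetohydrodynamic equations}
Both models take the form
\begin{equation}\label{main}
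u_{tt}=\partial_x\nabla W(u_x),\qquad u(t,0)=u(t,\pi)=0,\qquad u:\mathbb R\times[0,\pi]\to\mathbb R^n .
\end{equation}
We abbreviate them as follows.
\begin{itemize}
\item ES: the planar elastic string. The position $\mathbf r=(u_1,x+u_2)$ solves
\[
\mathbf r_{tt}=\partial_x\Big(\mathsf N(|\mathbf r_x|)\frac{\mathbf r_x}{|\mathbf r_x|}\Big),
\]
where the tension $\mathsf N$ is a smooth function. We choose units such that $\mathsf N(1)=1$, and assume that $\kappa^2:=\mathsf N'(1)>0$. Then $\kappa>0$ is the ratio of the longitudinal speed to the transverse speed.
\item MHD: plane-symmetric, isentropic, ideal magnetohydrodynamics between two rigid conducting walls. Let $x$ be the mass coordinate, $\tau$ the specific volume, $(v_n,v_\perp)$ the velocity and $(1,B_\perp)$ the magnetic field. With $b=\tau B_\perp\in\mathbb R^2$ and a smooth pressure law $\mathsf P$,
\[
\tau_t=\partial_xv_n,\quad b_t=\partial_xv_\perp,\quad \partial_tv_n=-\partial_x\big(\mathsf P(\tau)+\tfrac12|B_\perp|^2\big),\quad \partial_tv_\perp=\partial_xB_\perp .
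\]
We perturb the rest state $\tau=1$, $B_\perp=(B,0)$, where $B>0$, and assume that $a^2:=-\mathsf P'(1)>0$. The unknown $u$ is the displacement of the fluid, and $u_1$ is its component orthogonal to both the $x$--direction and the background field.
\end{itemize}
In either case, $\cos(t)\sin(x)e_1$ solves the linearized equation.

\subsection{Main results and general strategy}

\begin{Assump}\label{A0}
For the two models, we require the following.
\begin{itemize}
\item ES: $\kappa$ is irrational and $2\mathsf N''(1)\ne(\kappa^2-1)(3\kappa^2+1)$.
\item MHD: $a>0$ is arbitrary and $B$ lies outside a countable set $\mathcal B_a$, given in Section \ref{S4}.
\end{itemize}
\end{Assump}

For Hooke's law, $\mathsf N''=0$ and $\kappa^2=\ell/(\ell-1)$, where $\ell>1$ is the ratio of the stretched length to the natural length. Hence only countably many $\ell$ are excluded.

\begin{theorem}[Main result 1: Time-periodic solutions to both models]\label{T1}
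Consider ES or MHD under Assumptions \ref{A0}, and let $r\ge2$ be an integer. There are an uncountable set $\mathcal E\subset(0,1)$ accumulating at zero and distinct solutions $u_\ep\in C^r(\mathbb R\times[0,\pi])$, $\ep\in\mathcal E$, such that
\begin{enumerate}
\item $u_\ep$ is even in $t$ and has minimal period $2\pi/\omega_\ep$, where $\omega_\ep^2=1+\Omega_1\ep^2+O(\ep^3)$,
\item the odd $2\pi$--periodic extension of $u_\ep$ in $x$ is a $C^r$ solution on $\mathbb R^2$,
\item $\|u_\ep-\ep\cos(\omega_\ep t)\sin(x)e_1\|_{C^r(\mathbb R\times[0,\pi])}\lesssim\ep^2$.
\end{enumerate}
Here $\Omega_1=(\kappa^2-1)(3\kappa^2+1)/(16\kappa^2)$ for ES, and $\Omega_1=-1/(16a^2)$ for MHD.
\end{theorem}

We deduce this from a result on the general system \eqref{main}. Let $W$ be smooth near $0\in\mathbb R^n$, with $\nabla W(0)=0$ and $\nabla^2W(0)=\cc^2$. Here $\cc=\diag(c_1,\dots,c_n)$ has distinct positive entries and $c_1=1$. Let $\nu_i(p)$ be the eigenvalue of $\nabla^2W(p)$ close to $c_i^2$, and set
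\[
\beta_i=\partial_1^2\partial_iW(0),\qquad \eta_i=\partial_1^2\nu_i(0).
\]
The backreaction of the quadratic terms is described by the Fourier multiplier
\[
\fm(l,k)=\sum_{i\ge2}\frac{\beta_i^2k^2}{c_i^2k^2-l^2}\quad(k\neq0),\qquad \fm(l,0)=0 .
\]
We write $\fm_*=\fm(1,1)$ and
\begin{equation}\label{Omega}
\Omega_j=\tfrac1{16}\big(4\fm_*-\fm(j-1,j+1)-\fm(j+1,j-1)\big),\qquad j\ge1 .
\end{equation}

\begin{theorem}[Main result 2: Linearly degenerate families]\label{T2}
Assume that
\begin{enumerate}
\item[(A1)] $W$ is even in $p_1$, and $c_2,\dots,c_n$ are irrational,
\item[(A2)] $\eta_1=\fm_*$,
\item[(A3)] $\Omega_j\neq\Omega_1$ for all $j\ge2$, and $\eta_i\ne8c_i^2\Omega_1$ for all $1\le i\le n$.
\end{enumerate}
Then the conclusions of Theorem \ref{T1} hold for \eqref{main}, with $\Omega_1$ given by \eqref{Omega}.
\end{theorem}

Condition (A2) says that $\nu_1$ is constant to second order along the integral curve of its eigenvector through $0$. It therefore holds when the first family is linearly degenerate. The other families may be genuinely non-linear.

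The linearized problem is completely resonant, since its kernel contains $\cos(jt)\sin(jx)e_1$ for every $j$. For semilinear problems of this type, Bambusi--Paleari \cite{BP} choose a frequency of constant type, for which the wave operator has a bounded inverse off the kernel, and continue a non-degenerate zero of the resonant system. Chatzikaleas--Smulevici \cite{CS} extend this scheme to non-resonant quadratic terms by adding their backreaction to the resonant system. This is the idea on which we build. In our setting the corrected resonant system turns out to be diagonal (Lemma \ref{Lres}).

A bounded inverse is not enough for a quasilinear equation. We therefore straighten the characteristics of each family and decouple the families, up to a remainder of size $\ep^2$ that gains one derivative in a first-order formulation. If the rotation numbers of the characteristics satisfy the condition of \cite{BP} with a constant $A\ep^2$, where $A$ is large, then this remainder is harmless at high frequencies. The low frequencies are controlled by the resonant system. There are $n$ rotation numbers but only one parameter $\ep$. We prescribe all of them at the cost of $n$ counterterms, show that the counterterms vanish along a Lipschitz curve, and find Diophantine points on that curve.

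\subsection{Remarks}
(Higher modes) The functions $j^{-1}u_\ep(jt,jx)$ solve \eqref{main} and bifurcate from the $j$--th transverse mode. In particular, all these modes persist.

(Speeds) Apart from irrationality, no arithmetic condition is placed on the $c_i$. Rational ratios are not treated.

(Cantor--like set) We prove that $\mathcal E$ is uncountable. We do not claim that it has positive measure, nor that the solutions are stable.

(Regularity) The integer $r$ is arbitrary, but $\mathcal E$ depends on it.

(Sharpness) Condition (A2) cannot be dropped, see Remark \ref{Rnec}.

\subsection{Previous works}
For completely resonant semilinear wave equations, see \cite{BP,BB03,BB06,CS,BLS,FM}. Non-resonant quadratic terms were also treated by Berti--Bolle \cite{BB03,BB06}. Berti--Biasco--Procesi \cite{BBP} allow first derivatives in the non-linearity of a scalar massive equation, and Baldi \cite{Bal} treats the forced Kirchhoff equation. In three dimensions, strings have whirling motions that are steady in a rotating frame and reduce to ordinary differential equations \cite{Cau}. Planar vibrations admit no such reduction.

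The closest work on hyperbolic conservation laws is that of Temple--Young \cite{TY}, on periodic sound waves over a generic non-constant entropy profile. There the background makes the spectrum non-resonant and there is a single acoustic speed. Here the background is constant, and several families interact.

Our proof borrows several standard devices. Conjugating the linearized operator to constant coefficients, after passing to a high-order approximate solution, follows Iooss--Plotnikov--Toland \cite{IPT}, see also \cite{BBM}. The decoupling is that of Taylor \cite{Tay}. Counterterms are due to Moser \cite{Mos}, and approximate inverses to Zehnder \cite{Zeh}. The final selection of parameters is in the spirit of Schmidt \cite{Sch}.

\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{S2}: we compute the resonant system and construct approximate solutions.
\item Section \ref{S3}: we prove Theorem \ref{T2}.
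\item Section \ref{S4}: we verify (A1)--(A3) for ES and MHD, which proves Theorem \ref{T1}.
\end{itemize}

\subsection{Notation}
Functions are defined on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, and $(l,k)$ is dual to $(t,x)$. We call $g$ \emph{even} if $g(-t,-x)=g(t,x)$ and \emph{odd} if $g(-t,-x)=-g(t,x)$. We write $\check g(t,x)=g(t,-x)$, $\langle g\rangle$ for the mean, and $\|g\|_s$ for the $H^s(\mathbb T^2)$ norm. The operator $\partial_x^{-1}$ is set to zero on the modes $k=0$.

\section{The PDEs in Fourier space and 1--mode data}\label{S2}

We assume (A1)--(A3) in this section and the next.

\subsection{First-order formulation}
Let $\nn(p)=\nabla W(p)-\cc^2p$. We look for $\theta>0$ and an even function $Y:\mathbb T^2\to\mathbb R^n$ with $\langle Y\rangle=0$ such that
\begin{equation}\label{Y}
Y_t=\theta\,\partial_x\big(\cc Y+\nn(p)\big),\qquad p:=\tfrac12\cc^{-1}(Y+\check Y).
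\end{equation}
Set $v=\frac12(Y-\check Y)$. Then $p$ is even and $v$ is odd in each variable separately. Splitting \eqref{Y} according to parity in $x$ gives $p_t=\theta v_x$ and $v_t=\theta\partial_x\nabla W(p)$. The $x$--mean of $p$ is thus constant in time, and hence zero. Consequently
\begin{equation}\label{u}
u(t,x)=\int_0^xp(t/\theta,y)\,dy
\end{equation}
solves \eqref{main}, with frequency $\omega=1/\theta$.

Let $L_0=\partial_t-\cc\,\partial_x$, let $Q$ be the orthogonal projection onto the functions $g(x+t)e_1$, and let $P=1-Q$. The symbol $l-c_ik$ vanishes for $(l,k)\neq0$ only if $i=1$ and $l=k$. So $L_0$ is invertible on the trigonometric polynomials of zero mean in the range of $P$.

\subsection{The resonant system}

\begin{lemma}[The resonant operator]\label{Lres}
Let $f=\sum\hat f_je^{\mathrm ijy}$ be a real, even trigonometric polynomial with $\hat f_0=0$. Insert
\[
Y=2\ep f(x+t)e_1+\ep^2Y^{(2)}+\ep^3Y^{(3)},\qquad\theta=1+\ep^2\theta_2
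\]
into \eqref{Y}. The equation at order $\ep^2$ is always solvable. The equation at order $\ep^3$ is solvable if and only if
\[
\mathcal M_j(f,\theta_2):=\Big(2\theta_2+\sum_{b\in\mathbb Z}\hat f_b^{\,2}\big[2\fm_*-\fm(j-b,j+b)\big]\Big)\hat f_j=0,\qquad j\ge1 .
\]
\end{lemma}

\begin{proof}
At first order, $p^{(1)}=qe_1$ with $q=f_++f_-$ and $f_\pm=f(x\pm t)$. Since $W$ is even in $p_1$, the second-order equation is
\[
L_0Y^{(2)}=\tfrac12\partial_x(q^2)\sum_{i\ge2}\beta_ie_i .
\]
Its right-hand side has no $Q$--component. Solving it in Fourier space gives, for $i\ge2$,
\begin{equation}\label{p2}
\widehat{p^{(2)}_i}(l,k)=-\frac{\beta_i}{2}\frac{k^2}{c_i^2k^2-l^2}\,\widehat{q^2}(l,k),\qquad\text{so that}\qquad\sum_{i\ge2}\beta_ip_i^{(2)}=-\tfrac12\fm(D)q^2,
\end{equation}
where the modes $k=0$ vanish.

Second-order perturbation theory for $\nu_1$ gives $\eta_1=\partial_1^4W(0)-2\fm_*$. So (A2) is equivalent to $\partial_1^4W(0)=3\fm_*$, and the coefficient of $\ep^3$ in the first component of $\nn(p)$ is
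\[
q\sum_{i\ge2}\beta_ip^{(2)}_i+\tfrac16\partial_1^4W(0)q^3=\tfrac12q\,\big(\fm_*-\fm(D)\big)q^2 .
\]
The multiplier $\fm_*-\fm$ vanishes when $|l|=|k|\ne0$. Therefore
\[
\tfrac12\big(\fm_*-\fm(D)\big)q^2=\fm_*\sum_b\hat f_b^{\,2}+\sum_{j,b}\big[\fm_*-\fm(j-b,j+b)\big]\hat f_j\hat f_b\,e^{\mathrm ij(x+t)+\mathrm ib(x-t)} .
\]
We multiply by $q$ and keep the functions of $x+t$. The first term contributes through $f_+$, and the second only through $f_-$. Adding $2\theta_2f_+$, we find that the coefficient of $e^{\mathrm ij(x+t)}$ is $\mathcal M_j$.
\end{proof}

\begin{lemma}[The 1--mode is a non-degenerate zero]\label{Lzero}
Let $f^0=\frac12\cos$ and $\theta_2=-\Omega_1/2$. Then $\mathcal M(f^0,\theta_2)=0$. On variations $(g,\dot\theta)$ with $\hat g_1=0$, the differential at this point is
\[
d\mathcal M_1=\tfrac12\dot\theta,\qquad d\mathcal M_j=(\Omega_j-\Omega_1)\,\hat g_j\quad(j\ge2).
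\]
In particular it is injective, and it is bijective on trigonometric polynomials.
\end{lemma}

\begin{proof}
Since $\hat f^0_{\pm1}=\frac14$, the sum over $b$ in $\mathcal M_j$ equals $\Omega_j$ at $f^0$. Its derivative in the direction $g$ vanishes, because $\hat f^0_b\hat g_b=0$ for all $b$. Now use (A3).
\end{proof}

\begin{remark}[Necessity of (A2)]\label{Rnec}
Suppose that (A1) holds but (A2) fails. Then \eqref{Y} has no sequence of solutions with $\ep\to0$, $\theta\to1$ and $Y=\ep\cos(x+t)e_1+O(\ep^2)$ in $L^\infty$. Indeed, \eqref{p2} would hold in the limit, mode by mode. The coefficient of $e^{\mathrm i(x+t)}$ in the equation gives $\theta-1=O(\ep^2)$. The coefficient of $e^{3\mathrm i(x+t)}$ then gives $(\partial_1^4W(0)-3\fm_*)\ep^3=o(\ep^3)$, a contradiction.
\end{remark}

\subsection{Approximate solutions}
The characteristic speeds of \eqref{Y} are $\pm\lambda_i$, where $\lambda_i=\theta\sqrt{\nu_i(p)}$. The change of variable $x\mapsto x+\psi_i(t,x)$ turns $\partial_t-\lambda_i\partial_x$ into $\partial_t-\varrho_i\partial_x$, with a constant \emph{rotation number} $\varrho_i$, precisely when
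\begin{equation}\label{psi}
\partial_t\psi_i-\lambda_i(1+\partial_x\psi_i)+\varrho_i=0 .
\end{equation}

\begin{lemma}[Approximate solutions of any order]\label{Lapp}
For every $M\ge2$ there are $Y^a,\theta^a,\psi^a_i,\varrho^a_i$, polynomial in $\ep$, which solve \eqref{Y} and \eqref{psi} up to errors that are smooth in $(\ep,t,x)$ and vanish to order $2M$ at $\ep=0$. The function $Y^a$ is an even trigonometric polynomial of zero mean, and the coefficient of $\cos(x+t)e_1$ in $Y^a$ is exactly $\ep$. The $\psi_i^a$ are odd trigonometric polynomials. Moreover,
\begin{gather*}
Y^a=\ep\cos(x+t)e_1+O(\ep^2),\qquad\theta^a=1-\tfrac12\Omega_1\ep^2+O(\ep^3),\qquad\psi_i^a=O(\ep),\\
\varrho^a_i=c_i+\Gamma_i\ep^2+O(\ep^3),\qquad\Gamma_i:=\frac{\eta_i-8c_i^2\Omega_1}{16c_i}\ne0 .
\end{gather*}
\end{lemma}

\begin{proof}
We construct formal series $Y=\sum\ep^kY^{(k)}$ and $\theta=1+\sum_{k\ge2}\ep^k\theta_k$, starting from Lemma \ref{Lzero}. The $P$--equation of order $k$ determines $PY^{(k)}$ from terms of lower order. For $k\ge2$, consider the $Q$--equation of order $k+2$. It does not contain $QY^{(k+1)}$, because the first component of $\nn(qe_1)$ has no quadratic part. Once $PY^{(k+1)}$ is substituted, it is affine in $(QY^{(k)},\theta_{k+1})$, with linear part $d\mathcal M$. Lemma \ref{Lzero} determines these unknowns.

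Since $\nu_i$ is even in $p_1$, we have $\lambda_i=c_i+\sum_{k\ge2}\ep^k\lambda_i^{(k)}$. Using $q=\cos t\cos x$, $\langle q^2\rangle=\frac14$ and $\langle p^{(2)}\rangle=0$, we get $\langle\lambda_i^{(2)}\rangle=\Gamma_i$. We write $\psi_i=\sum_{k\ge1}\ep^k\psi_i^{(k)}$. At order $k$, equation \eqref{psi} reads
\[
(\partial_t-c_i\partial_x)\psi_i^{(k)}=\lambda_i^{(k)}-\varrho_i^{(k)}+\sum_{2\le j<k}\lambda_i^{(j)}\partial_x\psi_i^{(k-j)} .
\]
For $i\ge2$, it is solvable once $\varrho_i^{(k)}$ is chosen to cancel the mean.

For $i=1$, let $Q$ also denote the projection of scalar functions onto functions of $x+t$. By \eqref{p2} and (A2),
\[
\lambda_1^{(2)}=\theta_2+\tfrac14\big(\fm_*-\fm(D)\big)q^2 ,
\]
so that $Q\lambda_1^{(2)}$ is the constant $\Gamma_1$. The equation of order two is therefore solvable. The solvability condition at order $k+2$ prescribes $\Gamma_1\partial_xQ\psi_1^{(k)}-\varrho_1^{(k+2)}$ as a known even function of $x+t$. Since $\Gamma_1\ne0$, it determines $Q\psi_1^{(k)}$ and $\varrho_1^{(k+2)}$. Truncating the series completes the proof.
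\end{proof}

\section{The method of Bambusi--Paleari for quasilinear systems}\label{S3}

\subsection{Preliminaries}
Fix
\[
m=r+10,\qquad s_*=18m+6,\qquad M=40m^2,
\]
and take the approximate solution of Lemma \ref{Lapp}. We will choose $A\ge1$, then an integer $k_0\ge3$, and finally a small $\ep_0>0$. Constants are independent of $\ep_0$, and $\ep$ ranges over $J=[\ep_0,2\ep_0]$. Define
\begin{gather*}
\mathcal W=\Big\{\varrho\in\mathbb R:\ |l-\varrho k|\ge\frac{A\ep_0^2}{|k|}\ \text{ for all }l,k\in\mathbb Z\text{ with }|k|\ge k_0\Big\},\\
\mathcal G=\big\{(\ep,\zeta)\in J\times\mathbb R^n:\ |\zeta|\le\ep_0^M,\ \ \varrho_i:=\varrho_i^a(\ep)+\zeta_i\in\mathcal W\text{ for all }i\big\}.
\end{gather*}
Replacing $(l,k)$ by $(k_0l,k_0k)$ shows that every $\varrho\in\mathcal W$ also satisfies
\begin{equation}\label{dio}
|l-\varrho k|\ge A k_0^{-2}\ep_0^2/|k|\qquad\text{for all }k\ne0 .
\end{equation}

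We identify $\mu\in\mathbb R^n$ with a diagonal matrix, and set
\[
\mathbf B(p,\theta,\mu)=\theta\begin{pmatrix}\cc+\mathsf b&\mathsf b\\-\mathsf b&-\cc-\mathsf b\end{pmatrix}+\begin{pmatrix}\mu&0\\0&-\mu\end{pmatrix},\qquad\mathsf b=\tfrac12\nn'(p)\cc^{-1}.
\]
Let $\Lambda_0=\diag(\cc,-\cc)$, and let $\Sigma$ exchange the two factors of $\mathbb R^n\times\mathbb R^n$. The matrix $\Lambda_0^{-1}\mathbf B$ is symmetric, and $\mathbf B$ anticommutes with $\Sigma$. Hence, near $(p,\theta,\mu)=(0,1,0)$,
\begin{equation}\label{T}
\mathbf B=T\diag(\lambda,-\lambda)T^{-1},\qquad T^{\top}\Lambda_0^{-1}T=\Lambda_0^{-1},
\end{equation}
with a unique $T$ close to the identity. This $T$ is smooth and commutes with $\Sigma$. The eigenvalues satisfy $\lambda_i(p,\theta,0)=\theta\sqrt{\nu_i(p)}$ and $\partial_{\mu_j}\lambda_i(0,1,0)=\delta_{ij}$.

Let $X$ be the space of even functions $w:\mathbb T^2\to\mathbb R^n$ with $\langle w\rangle=0$ and $\langle w_1\cos(x+t)\rangle=0$. Our unknown is $Z=(w,\vartheta,\phi,\mu)$, where $w\in X$, $\vartheta\in\mathbb R$, $\phi:\mathbb T^2\to\mathbb R^n$ is odd and $\mu\in\mathbb R^n$. Put
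\[
Y=Y^a+w,\qquad\theta=\theta^a+\vartheta,\qquad\psi=\psi^a+\phi,
\]
and define $\cF(Z)=\cF(Z;\ep,\zeta)=(F,G)$ by
\begin{align*}
F&=Y_t-\theta\,\partial_x\big(\cc Y+\nn(p)\big)-\mu\,w_x,\\
G_i&=\partial_t\psi_i-\lambda_i(p,\theta,\mu)(1+\partial_x\psi_i)+\varrho_i .
\end{align*}
Then $F$ is odd and $G$ is even. A zero of $\cF$ whose counterterm $\mu$ vanishes gives a solution of \eqref{Y}. We use the norms
\[
\|Z\|_s=\|w\|_s+|\vartheta|+\|\phi\|_s+|\mu|,\qquad\|(F,G)\|_s=\|F\|_s+\|G\|_{s+1}.
\]
Until the end of Section \ref{Sinv}, we assume that
\begin{equation}\label{ball}
(\ep,\zeta)\in\mathcal G,\qquad\|Z\|_{2m}\le\ep_0^m .
\end{equation}

The derivative of $F$ in $w$, acting on $\mathbf h=(h,\check h)$, is the first block component of $\mathbf h_t-\partial_x(\mathbf B\mathbf h)$. We replace the speeds in this operator by those which $\psi$ straightens exactly:
\begin{equation}\label{tilde}
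\tilde\lambda_i=\frac{\partial_t\psi_i+\varrho_i}{1+\partial_x\psi_i}=\lambda_i+\frac{G_i}{1+\partial_x\psi_i},\qquad\tilde\Lambda(t,x)=\diag\big(\tilde\lambda(t,x),-\tilde\lambda(t,-x)\big).
\end{equation}
Let $\mathbf L=\partial_t-\partial_x\circ T\tilde\Lambda T^{-1}$. It anticommutes with $\mathbf h\mapsto\mathbf h(-t,-x)$ and commutes with $\mathbf h\mapsto\Sigma\check{\mathbf h}$. We call these two maps the \emph{symmetries}. In particular, $\mathbf L(h,\check h)$ has the form $(f,\check f)$. We write $f=Lh$, and note that $L$ maps even functions to odd ones.

We use the standard tame estimates for smooth functions of functions, products and changes of variable \cite{Ham}. The last two read
\begin{align*}
\|gz\|_s&\lesssim\|g\|_{C^0}\|z\|_s+\|g\|_{C^s}\|z\|_0,\\
\|z(t,x+\psi)\|_s&\lesssim\|z\|_s+\|\psi\|_{C^{s+1}}\|z\|_0\qquad(\|\psi\|_{C^1}\le\tfrac12),
\end{align*}
and the second also holds for the inverse change of variable. For $\ep^2\le\sigma\le1$, we write $\cR\in\cO(\sigma)$ if
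\[
\|\cR z\|_s\le C\big(\sigma\|z\|_s+\|Z\|_{s+6}\|z\|_0\big),\qquad0\le s\le s_*+2 .
\]
We write $\cR\in\cO^{-1}(\sigma)$ if both $\cR$ and $\partial_x\cR$ belong to $\cO(\sigma)$. By \eqref{ball}, the sizes $\sigma$ multiply under composition. Here and below, an estimate is asserted whenever its right-hand side is finite.

\subsection{Reduction to constant coefficients}
Let $\cD=\partial_t-\diag(\varrho,-\varrho)\partial_x$.

\begin{lemma}[Decoupling and straightening]\label{Lred}
There is an invertible operator $\mathcal U$, commuting with the symmetries, such that $\mathcal U^{\pm1}\in\cO(1)$ and
\[
\mathcal U^{-1}\mathbf L\,\mathcal U=\cD+\cR_0+\cR .
\]
Here $\cR\in\cO^{-1}(\ep^2)$, while $\cR_0\in\cO(\ep)$ has its range in the modes $|k|\le2$. The constants do not depend on $A$ or $k_0$.
\end{lemma}

\begin{proof}
All the coefficients below are smooth functions of $\ep,\zeta,t,x$ and of at most two derivatives of $Z$. Their expansions in $\ep$ therefore give bounds in the classes $\cO$, by the tame estimates and \eqref{ball}.

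\emph{Step 1: the principal part.} Let $\cD_1=\partial_t-\partial_x\circ\tilde\Lambda$. Then
\[
T^{-1}\mathbf LT=\cD_1+\mathbf E,\qquad\mathbf E=T^{-1}T_t-T^{-1}T_x\tilde\Lambda .
\]
By \eqref{T}, the matrices $\Lambda_0^{-1}T^{-1}T_t$ and $\Lambda_0^{-1}T^{-1}T_x$ are antisymmetric. So $\mathbf E$ has zero diagonal. Since $W$ is even in $p_1$,
\[
\tilde\Lambda=\Lambda_0+O(\ep^2),\qquad\mathbf E=\ep\mathbf E_1+O(\ep^2).
\]
Here $\mathbf E_1$ contains only the frequencies $(\pm1,\pm1)$. Its entry $(\alpha,\alpha')$ vanishes unless exactly one of the corresponding diagonal entries $d_\alpha,d_{\alpha'}$ of $\Lambda_0$ equals $\pm1$.

\emph{Step 2: the terms of order zero.} The entries of $\tilde\Lambda$ are uniformly distinct. So there is a unique matrix $\mathbf K=\ep\mathbf K_1+O(\ep^2)$ with zero diagonal and $[\tilde\Lambda,\mathbf K]=\mathbf E$. Let $\pi_j$ be the projection onto the modes $|k|\le j$. A direct computation gives
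\begin{multline*}
(\cD_1+\mathbf E)(1+\mathbf K\partial_x^{-1})-(1+\mathbf K\partial_x^{-1})\cD_1\\
=\big(\mathbf K_t-(\tilde\Lambda\mathbf K)_x+\mathbf E\mathbf K\big)\partial_x^{-1}+\tilde\Lambda\mathbf K\pi_0-\mathbf K\pi_0\tilde\Lambda .
\end{multline*}
The right-hand side is $\ep\cR_1+\cO^{-1}(\ep^2)$, where
\[
\cR_1=(\partial_t\mathbf K_1-\Lambda_0\partial_x\mathbf K_1)\partial_x^{-1}+\mathbf E_1\pi_0 .
\]

\emph{Step 3: the remaining terms of size $\ep$.} Let $\cD_0=\partial_t-\Lambda_0\partial_x$. We solve
\[
[\cD_0,\mathcal K]=-\cR_1(1-\pi_1).
\]
The entry $(\alpha,\alpha')$ of the right-hand side is a sum of operators $e^{\mathrm i(\iota t+\iota'x)}g(D_x)$, with $\iota,\iota'=\pm1$ and $g(k)=O(1/|k|)$ supported in $|k|\ge2$. Commuting such an operator with $\cD_0$ multiplies $g(k)$ by
\[
\mathrm i\big(\iota-d_\alpha(k+\iota')+d_{\alpha'}k\big).
\]
One of $d_\alpha,d_{\alpha'}$ is $\pm1$, the other is irrational, and both $k$ and $k+\iota'$ are non-zero. So this factor never vanishes, and its modulus is $\gtrsim|k|$. Dividing by it defines $\mathcal K$, which gains two derivatives in $x$. It follows that $[\cD_1-\cD_0,\mathcal K]\in\cO^{-1}(\ep^2)$.

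Set $\Phi=1+\mathbf K\partial_x^{-1}+\ep\mathcal K$. Then $\Phi-1\in\cO^{-1}(\ep)$. By a Neumann series, $\Phi$ is invertible and $\Phi^{-1}-1\in\cO^{-1}(\ep)$. Hence
\[
\Phi^{-1}(\cD_1+\mathbf E)\Phi=\cD_1+\ep\cR_1\pi_1+\cO^{-1}(\ep^2).
\]

\emph{Step 4: straightening.} Let $U_i=x+\psi_i$. Define
\[
(\Psi z)_i=\partial_xU_i\cdot z_i(t,U_i)
\]
on the first $n$ components, and use the conjugates of these operators by $z\mapsto\check z$ on the last $n$. By \eqref{tilde}, $\partial_tU_i-\tilde\lambda_i\partial_xU_i=-\varrho_i$, which gives $\cD_1\Psi=\Psi\cD$. The operators $\Psi^{\pm1}$ lie in $\cO(1)$, and conjugation by $\Psi$ preserves $\cO^{-1}(\ep^2)$.

The range of $\cR_1\pi_1$ consists of sums $\sum_{|k|\le2}z_k(t)e^{\mathrm ikx}$. On these, $\Psi^{-1}-1$ multiplies each $z_k(t)$ by a function of size $\ep$. Therefore
\[
\ep\Psi^{-1}\cR_1\pi_1\Psi=\ep\cR_1\pi_1\Psi+\cO^{-1}(\ep^2).
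\]
We take $\mathcal U=T\Phi\Psi$ and $\cR_0=\ep\cR_1\pi_1\Psi$. The operators $T$ and $\Psi$ commute with the symmetries by construction. So do $\mathbf K\partial_x^{-1}$ and $\mathcal K$, because they are determined uniquely by equations that respect the symmetries.
\end{proof}

\subsection{Solution to the linearized P--equation}
Let $\Pi$ be the projection onto the finitely many modes with $|k|<k_0$ and $|l|\le1+2k_0\max_ic_i$. Let $\Pi^\perp=1-\Pi$.

\begin{lemma}[High frequencies]\label{Lhigh}
There is a constant $A$, independent of $k_0$, for which the following holds. Given $\Pi z$ and $g\in H^1$, the equation
\[
\Pi^\perp(\cD+\cR_0+\cR)z=\Pi^\perp g
\]
has a unique solution $\Pi^\perp z\in L^2$. It lies in $H^s$, $s\le s_*+1$, if $g\in H^{s+1}$ and $\|Z\|_{s+6}<\infty$. Moreover, every $h\in H^1$ with $Lh=f$ satisfies
\begin{equation}\label{high}
\|h\|_s\lesssim\|h\|_0+\ep^{-2}\big(\|f\|_{s+1}+\|Z\|_{s+7}(\|h\|_0+\|f\|_0)\big),\qquad s\le s_*+1 .
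\end{equation}
\end{lemma}

\begin{proof}
On the modes $|k|\ge k_0$, the symbol of $\cD^{-1}$ is bounded by $|k|/(A\ep_0^2)$. On the other modes in the range of $\Pi^\perp$, it is bounded by $1$. Lemma \ref{Lred} gives
\[
\|\cD^{-1}\Pi^\perp(\cR_0+\cR)z\|_s\le C(A^{-1}+\ep)\|z\|_s+C\ep^{-2}\|Z\|_{s+6}\|z\|_0,
\]
with $C$ independent of $A$ and $k_0$. Fix $A\geq1$ so that $C/A\le\frac14$. By \eqref{ball}, this operator has norm at most $\frac12$ on $L^2$. The displayed estimate then shows that its Neumann series also converges in $H^s$, and that
\[
\|z\|_s\lesssim\|\Pi z\|_0+\ep^{-2}\big(\|g\|_{s+1}+\|Z\|_{s+6}\|z\|_0\big).
\]
Taking $z=\mathcal U^{-1}(h,\check h)$ and $g=\mathcal U^{-1}(f,\check f)$ yields \eqref{high}.
\end{proof}

\subsection{Solution to the linearized Q--equation}
We now vary $\theta$ as well. Let $\mathsf y=\partial_x(\cc Y+\nn(p))$.

\begin{lemma}[Low frequencies]\label{Llow}
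For every odd $f\in H^2$, the equation
\begin{equation}\label{lin}
Lh-\dot\theta\,\mathsf y=f
\end{equation}
has a unique solution $(h,\dot\theta)\in(X\cap H^1)\times\mathbb R$. For $s\le s_*+1$, it satisfies
\begin{align}
\|h\|_0+\ep^{-1}|\dot\theta|&\lesssim\ep^{-2}\|f\|_2,\label{low}\\
\|h\|_s&\lesssim\ep^{-4}\big(\|f\|_{s+2}+\|Z\|_{s+7}\|f\|_2\big).\label{tame}
\end{align}
\end{lemma}

\begin{proof}
We first prove \eqref{low} as an a priori estimate, for all small $\ep_0$. If it fails, there is a sequence of solutions with $\ep\to0$,
\[
\|h\|_0+\ep^{-1}|\dot\theta|=1,\qquad\|f\|_2=o(\ep^2).
\]
Then $\|f+\dot\theta\,\mathsf y\|_2\lesssim\ep^2$, so that $h$ is bounded in $H^1$ by \eqref{high}. Along a subsequence, $h\to h^0\in X$ in $L^2$ and $\dot\theta/\ep\to\dot\theta^0$, with $\|h^0\|_0+|\dot\theta^0|=1$.

By \eqref{tilde} and \eqref{ball},
\[
L=L_0+\ep L_1+\ep^2L_2+O(\ep^3)\qquad\text{as operators }H^1\to L^2,
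\]
where $L_1$ and $L_2$ come from linearizing \eqref{Y} at $(Y^a,\theta^a)$. Their coefficients are trigonometric polynomials. So each Fourier coefficient of $L_1h$ or $L_2h$ involves only finitely many coefficients of $h$, and we can pass to the limit mode by mode.

The $P$--component of \eqref{lin} gives
\[
Ph^0=0,\qquad\ep^{-1}Ph\to-L_0^{-1}PL_1h^0 .
\]
Here we have used $\langle h\rangle=0$. We have $QL_1Q=0$, since the quadratic terms are non-resonant. Dividing the $Q$--component by $\ep^2$ therefore gives
\[
Q\big(L_2-L_1L_0^{-1}PL_1\big)h^0-\dot\theta^0\,\partial_xY^{(1)}=0 .
\]
This is the linearization of the computation in Lemma \ref{Lres}. It states that $d\mathcal M(g,\dot\theta^0)=0$, where $h^0=2g(x+t)e_1$ and $\hat g_1=0$. By Lemma \ref{Lzero}, $(h^0,\dot\theta^0)=0$, a contradiction. This proves \eqref{low}, and with it uniqueness.

For existence, write $(h,\check h)=\mathcal Uz$, with $z$ invariant under the symmetries, and solve for $\Pi^\perp z$ by Lemma \ref{Lhigh}. What remains is a finite linear system for $(\Pi z,\dot\theta)$. It consists of the $\Pi$--component of the equation and the $n+1$ conditions that define $X$. The unknown $\Pi z$ is even and the $\Pi$--component of the equation is odd, so that the former has exactly $n$ more coefficients, namely the constants. The system is thus square. It is injective by \eqref{low}, and hence solvable.

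Finally, \eqref{tame} follows from \eqref{high}, \eqref{low} and $\|\mathsf y\|_{s+1}\lesssim\ep+\|Z\|_{s+2}$.
\end{proof}

\subsection{An approximate inverse}\label{Sinv}
For $H=(h,\dot\theta,\dot\psi,\dot\mu)$, let $\dot\lambda_i$ be the corresponding variation of $\lambda_i(p,\theta,\mu)$. Set
\[
\mathcal L(Z)H=\Big(Lh-\dot\theta\,\mathsf y-\dot\mu\,w_x,\ \ \big((\partial_t-\tilde\lambda_i\partial_x)\dot\psi_i-\partial_xU_i\,\dot\lambda_i\big)_{i}\Big).
\]
By \eqref{tilde}, the difference $d\cF(Z)-\mathcal L(Z)$ is linear in $G$. In particular, it vanishes at the zeros of $\cF$. From now on, $K=\ep_0^{-m}$.

\begin{prop}[Tame inverse]\label{Pinv}
The operator $\mathcal L(Z)$ has an inverse $\mathsf R(Z)$, and
\begin{equation}\label{R}
\|\mathsf R(Z)\mathsf f\|_s\le K\big(\|\mathsf f\|_{s+m}+\|Z\|_{s+m}\|\mathsf f\|_m\big),\qquad0\le s\le s_* .
\end{equation}
If $\xi\in\mathbb R^n$ is constant, the $\mu$--component of $\mathsf R(Z)(0,-\xi)$ is $\xi+O(\ep|\xi|)$.
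\end{prop}

\begin{proof}
Let $\mathsf f=(f,g)$. For given $\dot\mu$, Lemma \ref{Llow} determines $(h,\dot\theta)$ from $f+\dot\mu\,w_x$. Writing $\dot\psi_i=\chi_i(t,U_i)$, the remaining equations become
\[
\big((\partial_t-\varrho_i\partial_x)\chi_i\big)(t,U_i)=g_i+\partial_xU_i\,\dot\lambda_i .
\]
By \eqref{dio}, they have a unique odd solution, with the loss of one derivative and a factor $C\ep^{-2}$, if and only if
\[
\big\langle(\partial_xU_i)^2\dot\lambda_i\big\rangle=-\big\langle g_i\,\partial_xU_i\big\rangle,\qquad1\le i\le n .
\]
This is a linear system for $\dot\mu$. Its matrix is the identity up to $O(\ep)$. Indeed, $\partial_xU_i=1+O(\ep)$ and $\partial_{\mu_j}\lambda_i=\delta_{ij}+O(\ep)$, while by \eqref{low} the dependence through $(h,\dot\theta)$ is $O(\ep^{-2}\|w\|_3)=O(\ep)$.

This proves the last claim, and gives $|\dot\mu|\lesssim\|g\|_0+\ep^{-2}\|f\|_2$. Together with \eqref{tame}, we obtain
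\[
\|H\|_s\lesssim\ep^{-8}\big(\|\mathsf f\|_{s+3}+\|Z\|_{s+8}\|\mathsf f\|_3\big).
\]
Since $m\ge10$, this implies \eqref{R} for small $\ep_0$.
\end{proof}

\subsection{Solution to the modified problem}

\begin{prop}[Existence with counterterms]\label{PNM}
For every $(\ep,\zeta)\in\mathcal G$, the map $\cF(\,\cdot\,;\ep,\zeta)$ has a zero $Z(\ep,\zeta)$ with $\|Z(\ep,\zeta)\|_{6m}\le\ep_0^{3m}$.
\end{prop}

\begin{proof}
Let $\delta=\ep_0^{M-1}$. Suppose that $Z$ and $Z+H$ lie in the ball \eqref{ball}. By Lemma \ref{Lapp} and the tame estimates,
\begin{gather*}
\|\cF(Z)\|_s\le\delta+K\|Z\|_{s+m}\quad(s\le s_*+m),\qquad\|\mathcal L(Z)H\|_m\le K\|H\|_{2m},\\
\|\cF(Z+H)-\cF(Z)-\mathcal L(Z)H\|_m\le K\|H\|_{2m}\big(\|H\|_{2m}+\|\cF(Z)\|_m\big).
\end{gather*}
The last estimate uses the extra derivative of $G$ in the norm of $\cF$.

Let $N_0=K^4$ and $N_{j+1}=N_j^{3/2}$. Let $S_j$ be the truncation to the modes with $1+l^2+k^2\le N_j^2$. Starting from $Z_0=0$, define
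\[
Z_{j+1}=Z_j+H_j,\qquad H_j=-S_j\mathsf R(Z_j)\cF(Z_j).
\]
Write $\rho_j=\|\cF(Z_j)\|_m$ and $\Xi_j=\delta+\|Z_j\|_{s_*+2m}$. As long as the iterates stay in the ball and $\rho_j\le1$, estimate \eqref{R} gives
\[
\|H_j\|_s\le2KN_j^s\rho_j,\qquad\|\mathsf R(Z_j)\cF(Z_j)\|_{s_*}\le2K^2\Xi_j .
\]
The second bound yields $\Xi_{j+1}\le N_j^{2m+1}\Xi_j$, and so $\Xi_j\le\delta N_j^{4m+2}$. Moreover,
\[
\cF(Z_j)+\mathcal L(Z_j)H_j=\mathcal L(Z_j)(1-S_j)\mathsf R(Z_j)\cF(Z_j).
\]
Therefore
\[
\rho_{j+1}\le6K^3N_j^{4m}\rho_j^2+2K^3N_j^{2m-s_*}\Xi_j\le N_j^{4m+1}\rho_j^2+\delta N_j^{-12m-3}.
\]
Our choice of $M$ ensures that $\delta N_0^{8m+2}\le\ep_0^{3m}$. By induction,
\[
\rho_j\le\delta(N_0/N_j)^{8m+2},\qquad\|H_j\|_{6m}\le\ep_0^{3m}N_j^{-2m-1}.
\]
So the iterates remain in the ball and converge in $\|\cdot\|_{6m}$ to a zero with the stated bound.
\end{proof}

\subsection{Removing the counterterms}

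\begin{lemma}[Dependence on the parameters]\label{Llip}
The function $\gamma(\ep,\zeta)=\mu(\ep,\zeta)-\zeta$ satisfies, on $\mathcal G$,
\[
|\gamma|\lesssim\ep_0^{M+1},\qquad|\gamma(\ep',\zeta')-\gamma(\ep,\zeta)|\lesssim\ep_0|\zeta'-\zeta|+\ep_0^3|\ep'-\ep| .
\]
\end{lemma}

\begin{proof}
Let $Z=Z(\ep,\zeta)$. Take any $\ep'\in J$, $|\zeta'|\le\ep_0^M$ and $Z'$ with $\|Z'\|_{6m}\le\ep_0^{3m}$. Put $H=Z'-Z$ and $\rho'=\|\cF(Z';\ep',\zeta')\|_{2m}$. The parameter $\zeta$ enters $\cF$ only through the term $(0,\zeta)$. By Lemma \ref{Lapp}, $\|\partial_\ep\cF(Z';\cdot,\zeta)\|_{2m}\lesssim\ep_0^{3m}$ on $J$. Since $d\cF(Z)=\mathcal L(Z)$, Taylor's formula gives
\begin{gather*}
\mathcal L(Z)H=-(0,\zeta'-\zeta)+E,\\
\|E\|_{2m}\lesssim\rho'+\ep_0^{3m}|\ep'-\ep|+\|H\|_{2m+2}^2 .
\end{gather*}
By interpolation and \eqref{R},
\[
\|H\|_{2m+2}^2\lesssim\|H\|_m\|H\|_{3m+4}\lesssim\ep_0^{3m}K\big(|\zeta'-\zeta|+\|E\|_{2m}\big).
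\]
We absorb the last term to find
\[
\|E\|_{2m}\lesssim\rho'+\ep_0^{3m}|\ep'-\ep|+\ep_0^{2m}|\zeta'-\zeta| .
\]
Proposition \ref{Pinv} now yields
\[
|(\mu'-\zeta')-(\mu-\zeta)|\lesssim\ep_0|\zeta'-\zeta|+\ep_0^3|\ep'-\ep|+K\rho' .
\]
The choice $Z'=Z(\ep',\zeta')$ proves the second claim. The choice $(Z',\ep',\zeta')=(0,\ep,0)$, for which $\rho'\lesssim\ep_0^{2M}$, proves the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Extend each component of $\gamma$ to $J\times\mathbb R^n$ by McShane's formula and truncate it, so that the bounds of Lemma \ref{Llip} still hold. By the contraction principle, the equation $\zeta=-\gamma(\ep,\zeta)$ has a solution $\zeta(\ep)$ for each $\ep\in J$. It satisfies $|\zeta(\ep)|\le\ep_0^M$, and its Lipschitz constant is $O(\ep_0^3)$. Let
\[
\varrho_i(\ep)=\varrho_i^a(\ep)+\zeta_i(\ep),\qquad c=\min_i|\Gamma_i|>0 .
\]
By Lemma \ref{Lapp}, for small $\ep_0$,
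\begin{equation}\label{twist}
c\,\ep_0|\ep-\ep'|\le|\varrho_i(\ep)-\varrho_i(\ep')|\le C\ep_0|\ep-\ep'|\qquad\text{on }J.
\end{equation}
If all the $\varrho_i(\ep)$ lie in $\mathcal W$, then $(\ep,\zeta(\ep))\in\mathcal G$ and $\mu(\ep,\zeta(\ep))=0$. We claim that this happens for uncountably many $\ep\in J$.

Let $R=2n+2$, and fix $k_0\ge3$ with $k_0^2>2AR/c$. Let $I\subset J$ be a closed interval of length $\ep_0R^{-j}$. Consider the conditions defining $\mathcal W$ for which
\[
k_0^2R^j\le k^2<k_0^2R^{j+1}.
\]
If $\varrho_i(\ep)$ violates one of them, it lies within $A\ep_0^2k_0^{-2}R^{-j}$ of the fraction $l/k$. Distinct fractions with such denominators are at least $k_0^{-2}R^{-j-1}$ apart, whereas $\varrho_i(I)$ has length at most $C\ep_0^2R^{-j}$. Hence, for small $\ep_0$ and uniformly in $j$, at most one value of $l/k$ is relevant for each $i$.

By \eqref{twist}, the points of $I$ excluded by this value form a set of diameter less than $\ep_0R^{-j-1}$. Divide $I$ into $R$ equal closed intervals. Each $i$ spoils at most two of them, so that at least two remain. Starting from $I=J$ and iterating, we obtain an uncountable set of $\ep$ that satisfy all the conditions.

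For such $\ep$, the function $Y=Y^a+w\in H^{6m}\subset C^r$ solves \eqref{Y}. The coefficient of $\cos(x+t)e_1$ in $Y$ is exactly $\ep$. So different $\ep$ give different solutions, and the period is minimal. Properties (1)--(3) follow from \eqref{u}, Lemma \ref{Lapp} and $\|Z\|_{6m}\le\ep_0^{3m}$. Finally, we let $\mathcal E$ be the union of these sets over a sequence $\ep_0\to0$.
\end{proof}

\section{Non--degeneracy conditions for the 1--modes}\label{S4}

\subsection{The elastic string}
Here $n=2$ and
\[
W(p)=\int_1^{\ell(p)}\mathsf N(y)\,dy-p_2,\qquad\ell(p)=\sqrt{p_1^2+(1+p_2)^2}.
\]

\begin{prop}[Non-degeneracy for the ES model]\label{PES}
Under Assumptions \ref{A0}, conditions (A1)--(A3) hold for ES, and $\Omega_1=(\kappa^2-1)(3\kappa^2+1)/(16\kappa^2)$.
\end{prop}

\begin{proof}
The eigenvalues of $\nabla^2W$ are $\nu_1=\mathsf N(\ell)/\ell$ and $\nu_2=\mathsf N'(\ell)$. So $c_2=\kappa$, and (A1) holds. Since $\partial_2\ell(0)=\partial_1^2\ell(0)=1$ and $\partial_1\ell(0)=0$, we have
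\[
\beta_2=\eta_1=\kappa^2-1,\qquad\eta_2=\mathsf N''(1),\qquad\fm(l,k)=\frac{(\kappa^2-1)^2k^2}{\kappa^2k^2-l^2}\quad(k\neq0).
\]
Thus $\fm_*=\kappa^2-1$, which is (A2). The value of $\Omega_1$ follows from \eqref{Omega}.

For $j\ge2$, bringing the fractions to a common denominator gives
\begin{align*}
16(\Omega_1-\Omega_j)&=\fm(j-1,j+1)+\fm(j+1,j-1)-\fm(0,2)\\
&=\frac{(\kappa^2-1)^2(\kappa^4-1)(j^2-1)^2}{\kappa^2\big(\kappa^2(j+1)^2-(j-1)^2\big)\big(\kappa^2(j-1)^2-(j+1)^2\big)}\ne0 .
\end{align*}
Finally,
\[
\eta_1-8\Omega_1=-\frac{\kappa^4-1}{2\kappa^2},\qquad\eta_2-8\kappa^2\Omega_1=\mathsf N''(1)-\tfrac12(\kappa^2-1)(3\kappa^2+1),
\]
and both are non-zero.
\end{proof}

\subsection{Magnetohydrodynamics}
Here $n=3$ and $u_x=(\tau-1,\,b-(B,0))$. Up to an affine function,
\[
W=-\int_1^\tau\mathsf P(y)\,dy+\frac{|b|^2}{2\tau}.
\]
We take $p_1$ to be the component of $b$ orthogonal to $(B,0)$. At the rest state, the Hessian in the other two variables is
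\[
\mathsf H=\begin{pmatrix}a^2+B^2&-B\\-B&1\end{pmatrix},\qquad\det(\mathsf H-z)=z^2-Sz+a^2,\qquad S:=a^2+B^2+1 .
\]
Its eigenvalues $c_\pm^2$ satisfy $(c_+^2-1)(c_-^2-1)=-B^2$, so that $0<c_-<1<c_+$. An orthogonal change of these two variables puts $W$ in the form required by Theorem \ref{T2}.

\begin{prop}[Non-degeneracy for the MHD model]\label{PMHD}
For every $a>0$, the set $\mathcal B_a$ of those $B>0$ for which one of (A1)--(A3) fails is countable. Moreover, $\Omega_1=-1/(16a^2)$.
\end{prop}

\begin{proof}
The function $W$ is even in $p_1$. The speeds $c_\pm$ are strictly monotone in $B$, so that (A1) fails only for countably many $B$.

We have $\nu_1=\partial_1^2W=1/\tau$. Hence $\eta_1=0$, and $(\beta_i)_{i\ge2}$ is the unit vector in the direction $-\partial_\tau$. With $z=l^2/k^2$, it follows that
\[
\fm(l,k)=\big((\mathsf H-z)^{-1}\big)_{11}=\frac{1-z}{z^2-Sz+a^2}.
\]
So $\fm_*=0$, which is (A2). Also $\Omega_1=-1/(16a^2)$, and $\eta_1\ne8\Omega_1$.

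For $j\ge2$ and $z=(j-1)^2/(j+1)^2$, the equality $\Omega_j=\Omega_1$ reads
\[
\frac{1-z}{z^2-Sz+a^2}-\frac{z(1-z)}{a^2z^2-Sz+1}=\frac1{a^2}.
\]
The left-hand side is a rational function of $S$ that tends to zero at infinity. So each $j$ excludes only finitely many $B$.

The remaining eigenvalues $\nu_\pm$ depend on $b$ only through $|b|$, and $\partial_1^2|b|=1/B$ at the rest state. Therefore
\[
\eta_\pm=B^{-1}\partial_B(c_\pm^2)=\pm\frac{2c_\pm^2}{\sqrt{S^2-4a^2}}.
\]
The equality $\eta_\pm=8c_\pm^2\Omega_1$ forces $S^2-4a^2=16a^4$, which excludes at most one more value of $B$.
\end{proof}

Theorem \ref{T1} follows from Theorem \ref{T2} together with Propositions \ref{PES} and \ref{PMHD}.

\end{document}
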